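\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}

\begin{document}

\title[Rough operators in high dimensions]
{A dimension-free weak $L_1$-estimate for rough singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homogeneous singular integral on $\R^d$ with angular part in $L\log L$ is of weak type $(1,1)$, together with its maximal truncation, with a constant independent of $d$. This removes the dimension from the theorems of Seeger and Lai. It also extends the recent answer to Stein's question on the Riesz transforms to the whole $L\log L$ class of Calder\'on and Zygmund. The proof replaces dyadic cubes by a Gaussian transport of mass, and Seeger's spherical caps by a pair of correlated Gaussian directions.
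\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove weak type $(1,1)$ estimates for rough singular integrals on $\R^d$ with constants that do not depend on $d$.

Let $d\geq2$, and let $\sigma$ be the rotation invariant probability measure on $S^{d-1}$. For $\Omega\in L_1(\sigma)$ with
\begin{equation}\label{cancel}
\int_{S^{d-1}}\Omega\,d\sigma=0,
\end{equation}
consider the operator
\[
T_\Omega f(x)=\mathrm{p.v.}\,\frac1{|S^{d-1}|}\int_{\R^d}\frac{\Omega(y/|y|)}{|y|^d}f(x-y)\,dy .
\]
Two maximal operators accompany it:
\begin{align*}
T_\Omega^*f(x)&=\sup_{0<\varepsilon<R}\Big|\int_\varepsilon^R\int_{S^{d-1}}\Omega(\theta)f(x-r\theta)\,d\sigma(\theta)\frac{dr}r\Big|,\\
M_\Omega f(x)&=\sup_{R>0}\int_R^{2R}\int_{S^{d-1}}|\Omega(\theta)f(x-r\theta)|\,d\sigma(\theta)\frac{dr}r .
\end{align*}
We measure $\Omega$ in the Orlicz norm
\[
\|\Omega\|_{L\log L}=\inf\Big\{a>0:\int_{S^{d-1}}\frac{|\Omega|}a\log\Big(e+\frac{|\Omega|}a\Big)d\sigma\leq1\Big\}.
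\]
With this normalization, the angular part of a Riesz transform has norm comparable to $1$ in every dimension.

Calder\'on and Zygmund \cite{CZ} proved that $T_\Omega$ is bounded on $L_p$, $1<p<\infty$, when $\Omega\in L\log L$. No weaker Orlicz condition suffices \cite{WZ}. After the work of Christ and Rubio de Francia \cite{CR} and of Hofmann \cite{Hof} in the plane, Seeger \cite{See} obtained the weak type $(1,1)$ of $T_\Omega$ in all dimensions. For $M_\Omega$ this endpoint is in \cite{CR}. For $T^*_\Omega$ it was reached only recently by Lai \cite{Lai1}; see also \cite{LX}. Hong, Wang, Wang and Xu \cite{HWWX} have extended Seeger's theorem to operator-valued functions, and related noncommutative results appear in \cite{Lai2,CLW,CL}. These proofs rest on dyadic cubes, and their constants grow with $d$. For instance, the exceptional projection of \cite{HWWX} already costs a factor $513^d$.

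Whether such growth is real was unknown even for scalar functions. Stein \cite{St3} proved dimension-free $L_p$ bounds for the Riesz transforms and asked in \cite{St4} for the endpoint. Janakiraman \cite{Jan} obtained the bound $C\log d$ for angular parts satisfying an $L_1$-Lipschitz condition. Stein's question was answered by Ouyang, Spector and Stockdale \cite{OSS}. They solve an obstacle problem $f=g+(-\Delta)^{1/2}u$ and use that $\nabla u$ vanishes where $u$ does. Ba\~nuelos, Hormozi and Volberg \cite{BHV} have pushed this method to second-order Riesz transforms and L\'evy multipliers, among other operators. The method needs the operator, composed with a Markov generator, to be local or to be dominated by that generator. This is a smoothness requirement which a rough kernel does not meet.

We show that the dimension plays no role for any kernel in the $L\log L$ class.

\begin{thm}\label{main}
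There is an absolute constant $C$ with the following property. Let $d\geq2$ and let $\Omega\in L\log L(S^{d-1})$ satisfy \eqref{cancel}. Then for every $f\in L_1(\R^d)$,
\[
\sup_{\lambda>0}\lambda\,\big|\{T_\Omega^*f>\lambda\}\big|\leq C\|\Omega\|_{L\log L}\|f\|_1 .
\]
The same estimate holds for $M_\Omega$, without the assumption \eqref{cancel}.
\end{thm}

Since $|T_\Omega f|\leq T_\Omega^*f$, the estimate holds for $T_\Omega$ as well. As far as we know, it is new for $T_\Omega$ even when $\Omega$ is smooth, and for $T^*_\Omega$ even in the case of a first-order Riesz transform. For maximal Riesz transforms, dimension-free bounds were known on $L_p$ for $1<p<\infty$ \cite{KWZ}. Let $\gamma$ denote the standard Gaussian measure on $\R^d$.

\begin{cor}\label{riesz}
Let $P$ be a homogeneous harmonic polynomial of degree $k\geq1$ on $\R^d$. Let $R_P^*$ be the maximal truncation of the Riesz transform $R_P$ with symbol $(-i)^kP(\xi)/|\xi|^k$. Then, with an absolute constant $C$,
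\[
\sup_{\lambda>0}\lambda\,\big|\{R_P^*f>\lambda\}\big|\leq \frac{C\,\|P\|_{L_2(\gamma)}}{2^{k/2}\,\Gamma(k/2)}\,\|f\|_1 .
\]
\end{cor}

The proof of Theorem \ref{main} does not use the earlier endpoint theorems. It has four ingredients.

\smallskip
(i) Dilating a cube multiplies its volume by an exponential factor, so we use no cubes. Instead, we move as much of the mass of $f$ as possible, one scale after another, into a density bounded by $1$. This is akin to the filling scheme \cite{Rost} and to the decomposition of \cite{OSS}. The new point is that a move at scale $2^j$ must be a Gaussian step reweighted by a factor at most $2$. This splits $f$ itself into pieces $f_j$, with geometric decay on both sides of the scale $2^j$ (Theorem \ref{CZ}). The good function is then smoothed as in \cite{DM}.

\smallskip
(ii) We write the kernel as an average over a Gaussian direction $Y$, in the manner of Pisier \cite{Pis}. The source of our gain is Seeger's observation \cite{See}: a kernel that is smooth along rays sees only frequencies almost perpendicular to the ray, and few rays are almost perpendicular to a given frequency. We replace his net of caps by a second Gaussian direction $X$, strongly correlated with $Y$. His microlocal cutoffs become singular integrals $P_X$ concentrated near the ray through $X$.

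\smallskip
(iii) In high dimensions the heat averages of $f_j$ are bounded only up to a small error in $L_1$, while $P_X$ is not bounded on $L_\infty$. We control this error by a local $L_2$-estimate for $P_X$, which follows from a joint Mellin and Hermite expansion (Lemma \ref{cone} (iii)).

\smallskip
(iv) For the maximal truncation, we group the scales according to an overlap function. This moves the truncation from the output variable to the input variable (Lemma \ref{max}). Grouping scales by overlap has precedents in \cite{KL,Lai1}.

\medskip
Section \ref{sec:CZ} contains the decomposition, and Section \ref{sec:int} the estimates for the rough part of the kernel. Theorem \ref{main} is proved in Section \ref{sec:proof}, which ends with a remark on what the theorem does not cover. Corollary \ref{riesz} is derived in the Appendix.

The letter $C$ always denotes an absolute constant, not necessarily the same at each occurrence.

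\section{A dimension-free Calder\'on--Zygmund decomposition}\label{sec:CZ}

The letters $X,Y,Z,W$ denote Gaussian vectors with law $\gamma$. We write
\[
H_tF(x)=\E F(x+\sqrt t\,Y),\qquad H^*F=\sup_{t\geq0}H_t|F| .
\]
We shall use three classical facts, all with absolute constants.
\begin{enumerate}[(A)]
\item $\|H^*F\|_2\leq C\|F\|_2$; see \cite[Chapter III]{St1}.
\item The operator $F\mapsto\sup_{t>0}t^{-1}\int_0^tH_s|F|\,ds$ is of weak type $(1,1)$; see \cite[Section VIII.7]{DS}.
\item For $0\leq a\leq1$, the Mehler operator $U_a\Theta(z)=\E\Theta(az+\sqrt{1-a^2}\,W)$ acts on the $n$-th Hermite chaos of $L_2(\gamma)$ as multiplication by $a^n$; see \cite[Chapter 4]{Jans}.
\end{enumerate}
If $h_j\geq0$ and each $\mathcal S_j$ is an average of operators $H_t$, then (A) and duality give
\begin{equation}\label{dualmax}
\Big\|\sum_j\mathcal S_jh_j\Big\|_2\leq C\Big\|\sum_jh_j\Big\|_2 .
\end{equation}
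Applying (C) to $\Theta=F(y+\sqrt s\,\cdot)$ with $a=\sqrt{t/s}$, we get
\begin{equation}\label{mehler}
\E\big|H_{s-t}F(y+\sqrt t\,Y)-H_sF(y)\big|^2\leq\frac ts\,H_s(|F|^2)(y),\qquad 0<t\leq s .
\end{equation}

For $\rho\in C_c^\infty(1/8,6)$ and $u>0$, put
\[
H_u^\rho=\int\rho(v)H_{u^2v}\,dv .
\]
Only four fixed functions $\rho$ will occur, so constants depending on $\rho$ are absolute.

\begin{lem}\label{smooth}
For $t,r,u>0$, $p\in\{1,\infty\}$ and $y\in\R^d$,
\begin{gather}
\|H_u^\rho(I-H_t)F\|_p\leq C\min\{1,tu^{-2}\}\|F\|_p,\label{sm1}\\
\E\big|H_u^\rho F(y+rY)-H_u^\rho F(y)\big|\leq Cru^{-1}\|F\|_\infty .\label{sm2}
\end{gather}
\end{lem}

\begin{proof}
The identity $H_u^\rho H_t=\int\rho(v-tu^{-2})H_{u^2v}\,dv$ gives \eqref{sm1}. By \eqref{mehler} with $t=r^2$ and $s=u^2v+r^2$,
\[
\E\big|H_u^\rho F(y+rY)-H_u^\rho H_{r^2}F(y)\big|\leq Cru^{-1}\|F\|_\infty .
\]
Together with \eqref{sm1}, this proves \eqref{sm2}.
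\end{proof}

By homogeneity, it is enough to decompose at height $1$.

\begin{thm}\label{CZ}
Let $0\leq f\in L_1(\R^d)$ and $j_0\in\Z$. There are a set $E$ and nonnegative functions $f_j,h_j$, which vanish for $j<j_0$ and for all large $j$, such that $f=\sum_jf_j$. With $g_j=H_{4^j}h_j$ and $g=\sum_jg_j$, we have
\[
f=g+\sum_j(f_j-g_j),
\]
and the following properties hold.
\begin{enumerate}[\rm(i)]
\item $|E|\leq C\|f\|_1$.
\item $\sum_jh_j\leq1$, $\ \|h_j\|_1=\|g_j\|_1=\|f_j\|_1$, and $\|g\|_2^2\leq C\|f\|_1$.
\item If $j>j_0$, then for almost every $y$ with $f_j(y)>0$ and all $r>0$,
\[
\PP(y+rY\notin E)\leq C4^{-j}r^2 .
\]
\item If $t\geq4^j$ and $\Phi$ is bounded, then
\[
\Big|\int\Phi\,(H_tf_j-H_{t-4^j}h_j)\Big|\leq C2^jt^{-1/2}\int\big(H_t|\Phi|^2\big)^{1/2}f_j .
\]
\item If $u\geq2^{j+2}$ and $\mu_j\in\{f_j,g_j\}$, then
\[
\|H_u^\rho(\mu_j-h_j)\|_1\leq C2^ju^{-1}\|f_j\|_1 .
\]
\end{enumerate}
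\end{thm}

\begin{proof}
We construct $f_j$ and $h_j$ by induction on $j\geq j_0$. For $w\in L_1(dy\otimes\gamma)$, put
\[
w^\flat(y)=\E w(y,Y),\qquad w^\sharp(x)=\E w(x-2^jY,Y).
\]
Call $w$ admissible if, almost everywhere,
\[
0\leq w(y,z)\leq2w^\flat(y),\qquad w^\flat\leq f-\sum_{i<j}f_i,\qquad w^\sharp\leq1-\sum_{i<j}h_i .
\]
The admissible functions form a nonempty closed convex subset of $L_1(dy\otimes\gamma)$. They are dominated by $2f(y)$, so this set is weakly compact. Choose an admissible $w_j$ with the largest integral, and set $f_j=w_j^\flat$ and $h_j=w_j^\sharp$. Then $\|h_j\|_1=\|f_j\|_1$, $\sum_jf_j\leq f$ and $\sum_jh_j\leq1$. Hence the set $F=\{\sum_jh_j=1\}$ has measure at most $\|f\|_1$.

Let $v_j=f-\sum_{i\leq j}f_i$. We claim that
\begin{equation}\label{saturate}
H_{4^j}\1_F\geq\tfrac12\quad\text{almost everywhere on }\{v_j>0\}.
\end{equation}
Suppose not. For $\eta>0$ let $O_\eta=\{\sum_{i\leq j}h_i<1-2\eta\}$. As $\eta\downarrow0$, these sets increase to a set containing $F^c$. So there are $\eta>0$ and a set $S$ of finite positive measure on which $v_j>\eta$ and $H_{4^j}\1_{O_\eta}>1/2$. Define
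\[
w(y,z)=\eta\,\1_S(y)\,\frac{\1_{O_\eta}(y+2^jz)}{H_{4^j}\1_{O_\eta}(y)} .
\]
Then $w^\flat=\eta\1_S$, $w\leq2w^\flat$ and $w^\sharp\leq2\eta\1_{O_\eta}$. Thus $w_j+w$ is admissible, contrary to the choice of $w_j$. This proves \eqref{saturate}.

For large $j$ we have $H_{4^j}\1_F\leq(2\pi4^j)^{-d/2}|F|<1/2$, so $v_j=0$. Hence the construction stops and $f=\sum_jf_j$. Put $E=\{H^*\1_F>1/4\}$. Then (i) follows from (A), and (ii) from \eqref{dualmax}.

To prove (iii), let $s=4^{j-1}$. We may assume $r^2<s$. Where $f_j(y)>0$ we have $v_{j-1}(y)>0$, so $H_s\1_F(y)\geq1/2$ by \eqref{saturate}. If $y+rY\notin E$, then $H_{s-r^2}\1_F(y+rY)\leq1/4$. By \eqref{mehler} and Chebyshev's inequality, this event has probability at most $16r^2/s$.

For (iv), observe that
\[
\int\Phi\,(H_{t-4^j}h_j-H_tf_j)=\int\E\Big[w_j(y,Y)\big(H_{t-4^j}\Phi(y+2^jY)-H_t\Phi(y)\big)\Big]dy .
\]
It remains to use $w_j(y,\cdot)\leq2f_j(y)$ and \eqref{mehler}.

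Finally, (iv) gives $\|H_tf_j-H_{t-4^j}h_j\|_1\leq C2^jt^{-1/2}\|f_j\|_1$, while $H_tg_j=H_{t+4^j}h_j$. Take $t=u^2v\geq4^j$ and integrate against $\rho(v)\,dv$. Replacing $u^2v\pm4^j$ by $u^2v$ amounts to translating $\rho$ by $4^ju^{-2}$, which costs $C4^ju^{-2}\|f_j\|_1$. This proves (v).
\end{proof}

Given this decomposition, we measure functions with the seminorm
\[
\|G\|_*=\sup\Big\{\int_S|G|:\ S\subset E^c,\ |S|\leq\|f\|_1\Big\}.
\]
Clearly
\begin{equation}\label{star}
\|G\|_*\leq\min\big\{\|\1_{E^c}G\|_1,\ \|f\|_1^{1/2}\|G\|_2,\ \|f\|_1\|G\|_\infty\big\}.
\end{equation}

\section{Intermediate estimates}\label{sec:int}

Fix $\beta\in C_c^\infty(1/2,2)$ with $\beta\geq0$ and $\sum_{i\in\Z}\beta(2^{-i}r)=1$ for $r>0$. For $\Omega\in L_1(\gamma)$, define
\begin{equation}\label{Ki}
K_iF(x)=K_i^\Omega F(x)=\int_0^\infty\beta(2^{-i}r)\,\E\big[\Omega(Y)F(x-rY)\big]\frac{dr}r .
\end{equation}
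This is a convolution with an integrable kernel of norm at most $\|\Omega\|_{L_1(\gamma)}$. Its transpose $K_i^\top$ is obtained by replacing $x-rY$ with $x+rY$.

Fix also $\rho_0\in C_c^\infty(2,3)$ with $\rho_0\geq0$ and $\int\rho_0=1$. Set
\[
Q_u=H_u^{\rho_0},\qquad\rho_1(v)=2\,(v\rho_0(v))',\qquad\rho_2(v)=\rho_1(v+1).
\]
Then $\rho_2$ is supported in $(1,2)$, has integral zero, and
\begin{equation}\label{deriv}
-u\,\partial_uQ_u=H_u^{\rho_1}=H_{u^2}H_u^{\rho_2}.
\end{equation}

In this section we assume only that $|\Omega|\leq1$. We fix an integer $m\geq4$ and write
\begin{gather*}
\delta=2^{-m/4},\qquad c=\sqrt{1-\delta^2},\qquad t_j=2^{j+m},\qquad u_j=\delta^2t_j,\\
\kappa_j(r)=\beta(r/t_j)/r,\qquad L_j=K_{j+m}(I-Q_{u_j}).
\end{gather*}
Thus $L_j$ is the high-frequency part of $K_{j+m}$. We extend $\kappa_j$ by zero to $\R$. For a Schwartz function $\phi$ and $z\in\R^d$, let
\[
P_z\phi(x)=\int_0^\infty H^{\rho_2}_{\delta\ell}\phi(x+\ell z)\,\frac{d\ell}\ell .
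\]
Since $\int\rho_2=0$, the integrand is $O(\ell^2)$ near $0$, and it is $O(\ell^{-d})$ at infinity. So the integral converges absolutely, uniformly in $x$ and $z$.

The first lemma replaces the microlocal estimates of \cite{See}.

\begin{lem}\label{cone}
Let $\psi\in C_c^\infty(\R^d)$ with $|\psi|\leq1$, and put $\psi_j=(I-Q_{u_j})\psi$. Let $X$ and $Z$ be independent, and let $Y=cX+\delta Z$. Then for all $j\in\Z$ and $y\in\R^d$,
\begin{enumerate}[\rm(i)]
\item $\E\|P_X\psi\|_2^2\leq C\delta\|\psi\|_2^2$;
\item $\displaystyle|L_j^\top\psi(y)|\leq C\delta+\int\kappa_j(r)\,\E|P_X\psi_j(y+rY)|\,dr$;
\item $\displaystyle\int\kappa_j(r)\,\E|P_X\psi_j(y+rY)|^2\,dr\leq C$.
\end{enumerate}
\end{lem}

The next two lemmas concern the decomposition of Theorem \ref{CZ}. In both, either $\mu_j=f_j$ for all $j$, or $\mu_j=g_j$ for all $j$.

\begin{lem}\label{linear}
For all measurable functions $\vartheta_j$ with $|\vartheta_j|\leq1$,
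\[
\Big\|\sum_jL_j(\vartheta_j\mu_j)\Big\|_*\leq C\delta^{1/2}\|f\|_1 .
\]
\end{lem}

\begin{lem}\label{max}
We have
\[
\Big\|\sup_{J\in\Z}\Big|\sum_{j>J}L_j\mu_j\Big|\,\Big\|_*\leq Cm\,2^{-m/24}\|f\|_1 .
\]
\end{lem}

We deduce Lemma \ref{linear} from Lemma \ref{cone} now. The other two proofs occupy the subsections below.

\begin{proof}[Proof of Lemma \ref{linear}]
The function to be estimated is integrable. By duality and mollification, it suffices to show that
\begin{equation}\label{dual}
\sum_j\int|L_j^\top\psi|\,\mu_j\leq C\delta^{1/2}\|f\|_1
\end{equation}
whenever $\psi\in C_c^\infty(\R^d)$, $|\psi|\leq1$ and $\|\psi\|_2^2\leq\|f\|_1$. Put
\[
\Phi_{j,r}(z)=\E|P_X\psi_j(z+crX)| .
\]
Since $Z$ is independent of $X$,
\begin{align*}
\E|P_X\psi_j(y+rY)|&=H_{\delta^2r^2}\Phi_{j,r}(y),\\
\E|P_X\psi_j(y+rY)|^2&\geq H_{\delta^2r^2}(\Phi_{j,r}^2)(y).
\end{align*}
So Lemma \ref{cone} (ii) bounds the left side of \eqref{dual} by
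\[
C\delta\|f\|_1+\sum_j\int\kappa_j(r)\int\Phi_{j,r}\,H_{\delta^2r^2}\mu_j\,dz\,dr .
\]

On the support of $\kappa_j$ we have $\delta r\geq2^j$. If $\mu_j=f_j$, we replace $H_{\delta^2r^2}\mu_j$ by $H_{\delta^2r^2-4^j}h_j$. By Theorem \ref{CZ} (iv), the Cauchy--Schwarz inequality in $r$ and Lemma \ref{cone} (iii), the total error is at most
\[
C\sum_j\frac{2^j}{\delta t_j}\int f_j(y)\Big(\int\kappa_j(r)\,\E|P_X\psi_j(y+rY)|^2dr\Big)^{1/2}dy\leq C\delta^3\|f\|_1 .
\]
If $\mu_j=g_j$, then $H_{\delta^2r^2}\mu_j=H_{\delta^2r^2+4^j}h_j$ exactly.

Now $P_X\psi_j=(I-Q_{u_j})P_X\psi$, so $H_t|P_X\psi_j|\leq2H^*(P_X\psi)$ for all $t\geq0$ and all $j$. In both cases the remaining term is therefore at most
\[
2\,\E\sum_j\int h_j(z)\int\kappa_j(r)\,H^*(P_X\psi)(z+crX)\,dr\,dz .
\]
The inner integral is at most $C\,\mathsf M_XH^*(P_X\psi)(z)$, where $\mathsf M_X$ is the one-dimensional Hardy--Littlewood operator in the direction $X$. Its norm on $L_2(\R^d)$ is an absolute constant. By (A), Theorem \ref{CZ} (ii) and Lemma \ref{cone} (i), the last display is at most
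\[
C\Big\|\sum_jh_j\Big\|_2\,\E\|P_X\psi\|_2\leq C\|f\|_1^{1/2}\delta^{1/2}\|\psi\|_2 .
\]
This proves \eqref{dual}.
\end{proof}

\subsection{Proof of Lemma \ref{cone}}
By \eqref{sm1}, for each of our functions $\rho$,
\begin{equation}\label{highpass}
\|H_u^\rho\psi_j\|_\infty\leq C\min\{1,(u_j/u)^2\},\qquad u>0 .
\end{equation}

(i) Let $\alpha(w)=\int\rho_2(v)e^{-w^2v/2}dv$, so that $|\alpha(w)|\leq Cw^2e^{-w^2/2}$. The symbol of $P_X$ at $\xi\neq0$ is
\[
\int_0^\infty\alpha(w)e^{iws}\,\frac{dw}w,\qquad s=\frac{X\cdot\xi}{\delta|\xi|}.
\]
The real random variable $s$ has density at most $\delta$. By Plancherel's theorem on $\R$, the expected square of the modulus of the symbol is at most
\[
2\pi\delta\int_0^\infty|\alpha(w)|^2w^{-2}dw\leq C\delta .
\]
Plancherel's theorem on $\R^d$ now gives (i).

(ii) Fix $y$ and $Y$, and consider
\[
\Lambda(\ell)=\int_\R\kappa_j(r-c\ell)\,Q_{\delta\ell}\psi_j(y+rY)\,dr,\qquad\ell>0 .
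\]
Then $\Lambda(0+)=\int\kappa_j(r)\psi_j(y+rY)\,dr$ and $\Lambda(\infty)=0$. By \eqref{deriv},
\begin{align*}
-\Lambda'(\ell)={}&c\int\kappa_j'(r-c\ell)\,Q_{\delta\ell}\psi_j(y+rY)\,dr\\
&+\frac1\ell\int\kappa_j(r)\,H^{\rho_1}_{\delta\ell}\psi_j(y+rY+c\ell Y)\,dr .
\end{align*}
By \eqref{highpass}, the integral over $\ell>0$ of the first term is bounded by
\[
C\|\kappa_j'\|_1\,u_j/\delta\leq C\delta .
\]
For the second term, write $X=cY+\delta W$, where $W=\delta X-cZ$ is independent of $Y$. By \eqref{deriv},
\[
H^{\rho_1}_{\delta\ell}\psi_j(y+rY+c\ell Y)=\E\big[H^{\rho_2}_{\delta\ell}\psi_j(y+rY+\ell X)\,\big|\,Y\big].
\]
Integrating in $\ell$, we obtain
\[
\Big|\Lambda(0+)-\int\kappa_j(r)\,\E\big[P_X\psi_j(y+rY)\,\big|\,Y\big]dr\Big|\leq C\delta .
\]
Since $L_j^\top\psi(y)=\E[\Omega(Y)\Lambda(0+)]$ and $|\Omega|\leq1$, assertion (ii) follows.

(iii) Let $t_j/2\leq r\leq2t_j$. Substituting $\ell=r\tau$ gives
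\begin{equation}\label{subst}
P_X\psi_j(y+rY)=\int_0^\infty H^{\rho_2}_{\delta r\tau}\psi_j(y+r\lambda_\tau Y_\tau)\,\frac{d\tau}\tau,
\end{equation}
where
\[
\lambda_\tau=\sqrt{(c+\tau)^2+\delta^2},\qquad Y_\tau=\frac{(c+\tau)X+\delta Z}{\lambda_\tau}.
\]
Each $Y_\tau$ has law $\gamma$. By \eqref{highpass}, the range $\tau>1$ contributes at most $C\delta^2$ to \eqref{subst}.

For $\tau\leq1$ we have $1\leq\lambda_\tau\leq2$. Put
\[
\varepsilon_\tau=(\delta\tau/\lambda_\tau)^2,\qquad a=a(\tau,v)=(1+\varepsilon_\tau v)^{-1/2},
\]
and
\[
\Psi(s)(z)=\1_{[t_j/2,\,8t_j]}(s)\,\psi_j(y+sz).
\]
Then $\Psi$ has norm at most $C$ in $L_2(ds/s;L_2(\gamma))$. For $1<v<2$ we have
\[
Y_\tau+\sqrt{\varepsilon_\tau v}\,W=a^{-1}\big(aY_\tau+\sqrt{1-a^2}\,W\big),\qquad t_j/2\leq r\lambda_\tau/a\leq8t_j,
\]
where $W$ is now independent of $(X,Z)$. Hence the integrand in \eqref{subst} equals
\[
\mathcal V_\tau(r)=\int\rho_2(v)\,\big[U_a\Psi(r\lambda_\tau/a)\big](Y_\tau)\,dv .
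\]
We use this formula to define $\mathcal V_\tau(r)$ for all $r>0$. By Fatou's lemma, it suffices to bound the norm of $\int_{\tau_0}^1\mathcal V_\tau\,d\tau/\tau$ in $L_2(dr/r;L_2(\gamma\otimes\gamma))$, uniformly in $\tau_0>0$.

Let $\widehat\Psi_n(\omega)$ be the component in the $n$-th chaos of the Mellin transform $\int\Psi(s)s^{-i\omega}ds/s$. By (C), the Mellin transform of $\mathcal V_\tau$ is
\[
\sum_{n\geq0}\lambda_\tau^{i\omega}\,q_\tau\Big(\frac{n-i\omega}2\Big)\,\widehat\Psi_n(\omega)(Y_\tau),\qquad q_\tau(\zeta)=\int\rho_2(v)(1+\varepsilon_\tau v)^{-\zeta}dv .
\]
For every $\tau$, the variable $\widehat\Psi_n(\omega)(Y_\tau)$ lies in the $n$-th chaos of $(X,Z)$ and has norm $\|\widehat\Psi_n(\omega)\|_{L_2(\gamma)}$. By Plancherel's theorem in $\omega$, orthogonality in $n$ and the triangle inequality in $\tau$, the required norm is at most
\begin{equation}\label{qsup}
C\sup_{\operatorname{Re}\zeta\geq0}\int_0^1|q_\tau(\zeta)|\,\frac{d\tau}\tau .
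\end{equation}

Let $\operatorname{Re}\zeta\geq0$. Since $\int\rho_2=0$ and $|(1+\varepsilon v)^{-\zeta}-1|\leq|\zeta|\varepsilon v$, we have $|q_\tau(\zeta)|\leq C|\zeta|\varepsilon_\tau$. On the other hand,
\[
(1+\varepsilon v)^{-\zeta}=-\frac{1+\varepsilon v}{\zeta\varepsilon}\,\partial_v(1+\varepsilon v)^{-\zeta},
\]
so an integration by parts gives $|q_\tau(\zeta)|\leq C(|\zeta|\varepsilon_\tau)^{-1}$. As $\delta^2\tau^2/4\leq\varepsilon_\tau\leq\delta^2\tau^2$, these two bounds show that \eqref{qsup} is at most $C$. \qed

\subsection{Proof of Lemma \ref{max}}
Choose $\rho_3\in C_c^\infty(1/8,6)$ with $\rho_3\geq0$ and $\rho_3=4$ on $[1/4,5]$. Put $\mathcal P_j=H^{\rho_3}_{t_j}$, and use the same symbol for its kernel.

The kernel of $K_{j+m}$ is dominated by that of $\int\frac{\beta(\sqrt v)}{2v}H_{t_j^2v}\,dv$. Here the weight is at most $2$ and is supported in $(1/4,4)$. Composition with $Q_{u_j}$ translates $v$ by at most $3\delta^4<1$. Hence the kernel of $L_j$ is dominated in modulus by $\mathcal P_j$.

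At the cost of a factor $m$, we may restrict all the indices $i,j,J$ to one residue class modulo $m$. Let $\eta=\delta^{1/6}=2^{-m/24}$, and define
\[
N_j=\mathcal P_jh_j,\qquad G_j=\sum_{i>j}N_i,\qquad G=\sum_iN_i .
\]
We shall need three error terms:
\begin{gather*}
D_0=G\,\1_{\{G>1/\eta\}},\qquad D_1=\sum_j|\mathcal P_j(\mu_j-h_j)|,\\
D_2(x)=\sum_j\int\mathcal P_j(x-y)\,\1_{\{|G_j(x)-G_j(y)|>\eta\}}\,\mu_j(y)\,dy .
\end{gather*}
By \eqref{dualmax}, $\|D_0\|_1\leq\eta\|G\|_2^2\leq C\eta\|f\|_1$. By Theorem \ref{CZ} (v), $\|D_1\|_1\leq C2^{-m}\|f\|_1$. Since $0\leq h_i\leq1$, the estimate \eqref{sm2} yields, for every $y$,
\[
\int\mathcal P_j(x-y)\,|G_j(x)-G_j(y)|\,dx\leq C\sum_{i>j}\frac{t_j}{t_i}\leq C2^{-m}.
\]
Hence $\|D_2\|_1\leq C\eta^{-1}2^{-m}\|f\|_1$. Altogether,
\begin{equation}\label{errors}
\|D_0+D_1+D_2\|_1\leq C\eta\|f\|_1 .
\end{equation}

For integers $0\leq k\leq\eta^{-2}$, put $\vartheta_j^k=\1_{\{G_j<(k-1)\eta\}}$. We claim that
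\begin{equation}\label{pointwise}
\sup_J\Big|\sum_{j>J}L_j\mu_j\Big|\leq\sum_{0\leq k\leq\eta^{-2}}\Big|\sum_jL_j(\vartheta_j^k\mu_j)\Big|+3\eta+D_0+D_1+D_2 .
\end{equation}
At a point where $G>1/\eta$, the left side is at most $\sum_j\mathcal P_j\mu_j\leq D_0+D_1$.

Suppose now that $G(x)\leq1/\eta$, and fix $J$. Choose $k$ with
\[
k\eta\leq G_J(x)<(k+1)\eta,
\]
and let $\mathcal I=\{j>J:G_j(x)\geq(k-2)\eta\}$. Since $G_j(x)$ decreases in $j$, the set $\mathcal I$ is an initial segment of $\{j>J\}$. Therefore
\[
\sum_{j\in\mathcal I}N_j(x)\leq G_J(x)-(k-2)\eta\leq3\eta .
\]
Let $y$ satisfy $|G_j(x)-G_j(y)|\leq\eta$. If $j\leq J$, then $G_j(y)\geq(k-1)\eta$, so $\vartheta_j^k(y)=0$. If $j>J$ and $j\notin\mathcal I$, then $\vartheta_j^k(y)=1$. Consequently,
\begin{align*}
\Big|\sum_{j>J}L_j\mu_j(x)-\sum_jL_j(\vartheta_j^k\mu_j)(x)\Big|&\leq\sum_{j\in\mathcal I}\mathcal P_j\mu_j(x)+D_2(x)\\
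&\leq3\eta+D_1(x)+D_2(x),
\end{align*}
which proves \eqref{pointwise}.

By Lemma \ref{linear}, \eqref{star} and \eqref{errors}, the right side of \eqref{pointwise} has $\|\cdot\|_*$-seminorm at most
\[
C(\eta^{-2}\delta^{1/2}+\eta)\|f\|_1\leq C\eta\|f\|_1 .
\]
This completes the proof. \qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Extend $\Omega$ to $\R^d\setminus\{0\}$ as a homogeneous function of degree zero. It then has the same distribution under $\gamma$ as under $\sigma$. With $K_i^\Omega$ as in \eqref{Ki}, put
\[
\mathcal T_\Omega f=\sup_{J\leq J'}\Big|\sum_{i=J}^{J'}K_i^\Omega f\Big| .
\]

\subsection{Dyadic decomposition and kernel estimates}
We first compare the Gaussian truncations with the sharp ones.

\begin{lem}\label{compare}
We have
\[
T_\Omega^*f\leq\mathcal T_\Omega f+CM_\Omega f,\qquad M_\Omega f\leq C\sup_iK_i^{|\Omega|}|f| .
\]
\end{lem}

\begin{proof}
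Since $|Y|$ and $Y/|Y|$ are independent,
\[
K_i^\Omega f(x)=\int_0^\infty\E\beta\big(2^{-i}r/|Y|\big)\int_{S^{d-1}}\Omega(\theta)f(x-r\theta)\,d\sigma(\theta)\frac{dr}r .
\]
For $s>0$ we have
\begin{equation}\label{norm}
\PP(|Y|>s\sqrt d)\leq s^{-2},\qquad\PP(|Y|<s\sqrt d)\leq\sqrt e\,s .
\end{equation}
The first bound is Chebyshev's inequality. The second is trivial unless $\sqrt e\,s\leq1$. In that case it follows from
\[
\PP(|Y|<s\sqrt d)\leq e^{d/2}\,\E e^{-|Y|^2/(2s^2)}\leq(\sqrt e\,s)^d .
\]

Given $\varepsilon>0$, choose $J$ with $2^J\sqrt d\leq\varepsilon<2^{J+1}\sqrt d$. The function $\sum_{i\geq J}\beta(2^{-i}r/|Y|)$ equals $1$ if $|Y|\leq2^{-J}r$, and equals $0$ if $|Y|\geq2^{1-J}r$. So \eqref{norm} gives
\[
\Big|\1_{(\varepsilon,\infty)}(r)-\sum_{i\geq J}\E\beta\big(2^{-i}r/|Y|\big)\Big|\leq C\min\{r/\varepsilon,\ \varepsilon/r\}.
\]
Applying this at both ends of the truncation proves the first inequality.

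By \eqref{norm}, the event $\sqrt d/4\leq|Y|\leq4\sqrt d$ has probability at least $1/2$. On this event, $\sum_{i=J-2}^{J+4}\beta(2^{-i}r/|Y|)=1$ for $\varepsilon\leq r\leq2\varepsilon$. This proves the second inequality.
\end{proof}

Write $|\Omega|=\Omega'+\|\Omega\|_1$. Then $\Omega'$ has mean zero, $\|\Omega'\|_{L\log L}\leq C\|\Omega\|_{L\log L}$, and
\[
\sup_iK_i^{|\Omega|}|f|\leq\mathcal T_{\Omega'}|f|+C\|\Omega\|_1\sup_{t>0}\frac1t\int_0^tH_s|f|\,ds .
\]
By Lemma \ref{compare} and (B), it remains to prove the weak type estimate for $\mathcal T_\Omega$ when $\Omega$ has mean zero.

We may assume that $f\geq0$ and $f\neq0$. By monotone convergence, we may also restrict $J$ and $J'$ to a finite interval $\mathcal J\subset\Z$. We keep the notation $\mathcal T_\Omega$ for the restricted operator. Apply Theorem \ref{CZ} to $f$ with $j_0<\min\mathcal J$. Note that this decomposition does not depend on $\Omega$.

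\begin{lem}\label{bounded}
Let $A>0$ and $N\geq1$. Suppose that $\Omega$ has mean zero, $\|\Omega\|_1\leq A$ and $\|\Omega\|_\infty\leq B=2^NA$. Then
\[
\|\mathcal T_\Omega f\|_*\leq CAN\|f\|_1 .
\]
\end{lem}

Let us see that this lemma implies the theorem. Normalize $\|\Omega\|_{L\log L}=1$, and put
\[
\Omega_0=\Omega\1_{\{|\Omega|\leq1\}},\qquad\Omega_n=\Omega\1_{\{2^{n-1}<|\Omega|\leq2^n\}}\quad(n\geq1).
\]
Then $\Omega=\sum_{n\geq0}(\Omega_n-\int\Omega_n\,d\sigma)$ in $L_1(\sigma)$. Lemma \ref{bounded} applies to the $n$-th term with $A=2\|\Omega_n\|_1+2^{-n}$ and $N=2n+1$. Since
\[
\sum_{n\geq0}(2n+1)\big(2\|\Omega_n\|_1+2^{-n}\big)\leq C,
\]
we get $\|\mathcal T_\Omega f\|_*\leq C_0\|f\|_1$ with an absolute constant $C_0$. It follows that the set $\{\mathcal T_\Omega f>2C_0\}\setminus E$ has no subset of measure $\|f\|_1$. Hence
\[
|\{\mathcal T_\Omega f>2C_0\}|\leq|E|+\|f\|_1\leq C\|f\|_1 .
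\]
Replacing $f$ by $2C_0f/\lambda$ gives the estimate at every level $\lambda$.

We turn to Lemma \ref{bounded}. Write $b_j=f_j-g_j$. Then
\begin{equation}\label{split}
\mathcal T_\Omega f\leq\mathcal T_\Omega g+\sum_{m\in\Z}\mathcal B_m,\qquad
\mathcal B_m=\sup_{J,J'\in\mathcal J}\Big|\sum_{j:\,J\leq j+m\leq J'}K_{j+m}b_j\Big| .
\end{equation}

\subsection{Estimate for the good function}
This step follows the scheme of \cite{DR}. The symbol of $K_i$ is $\E[\Omega(Y)\chi(2^iY\cdot\xi)]$, where
\[
\chi(s)=\int\beta(r)e^{-irs}\,\frac{dr}r
\]
is a Schwartz function. The variable $Y\cdot\xi/|\xi|$ is standard normal, and $\Omega$ has mean zero. So the symbol is bounded in modulus by
\begin{equation}\label{symbol}
C\min\big\{A,\ B\,2^i|\xi|,\ B\,(2^i|\xi|)^{-1}\big\}.
\end{equation}

Let $S_l$ be the multiplier with symbol $\1_{\{|\xi|\leq2^{-l}\}}$. We have
\[
\sup_l|S_lF|\leq H^*F+\Big(\sum_l|S_lF-H_{4^l}F|^2\Big)^{1/2}.
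\]
Thus (A) and Plancherel's theorem give $\|\sup_l|S_lF|\|_2\leq C\|F\|_2$.

For $n\in\Z$, put
\[
F_n=\sum_{i\in\mathcal J}K_i(S_{i+n}-S_{i+n+1})g .
\]
By \eqref{symbol}, $\|F_n\|_2\leq C\min\{A,B2^{-|n|}\}\|g\|_2$. Moreover,
\[
\sum_{i=J}^{J'}K_ig=\sum_{n\in\Z}(S_{J+n}-S_{J'+n+1})F_n .
\]
Consequently,
\begin{equation}\label{L2}
\|\mathcal T_\Omega g\|_2\leq C\sum_n\|F_n\|_2\leq CAN\|g\|_2 .
\end{equation}
By \eqref{star} and Theorem \ref{CZ} (ii), we conclude that $\|\mathcal T_\Omega g\|_*\leq CAN\|f\|_1$.

\subsection{Estimate for the bad functions}
For every $m$, Young's inequality gives
\begin{equation}\label{trivial}
\|\mathcal B_m\|_*\leq\sum_j\|K_{j+m}b_j\|_1\leq CA\|f\|_1 .
\end{equation}

\subsubsection{The scales $m\leq0$}
Here $j\geq j+m>j_0$. By Theorem \ref{CZ} (iii),
\begin{align*}
\|\1_{E^c}K_{j+m}f_j\|_1&\leq B\int f_j(y)\int\beta(2^{-j-m}r)\,\PP(y+rY\notin E)\,\frac{dr}r\,dy\\
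&\leq CB4^m\|f_j\|_1 .
\end{align*}
Next, let $|\psi|\leq1$. By the cancellation of $\Omega$ and \eqref{mehler},
\begin{align*}
\big|\E[\Omega(Y)H_{4^j}\psi(y+rY)]\big|&\leq B\,\E\big|H_{4^j}\psi(y+rY)-H_{4^j+r^2}\psi(y)\big|\\
&\leq B\,2^{-j}r .
\end{align*}
Since $g_j=H_{4^j}h_j$, duality gives $\|K_{j+m}g_j\|_1\leq CB2^m\|f_j\|_1$. Summing over $j$, we find
\begin{equation}\label{near}
\|\mathcal B_m\|_*\leq CB\,2^m\|f\|_1,\qquad m\leq0 .
\end{equation}

\subsubsection{The scales $m\geq4$}
We use the notation of Section \ref{sec:int} and write
\[
K_{j+m}b_j=K_{j+m}Q_{u_j}b_j+L_jf_j-L_jg_j .
\]
Since $u_j=2^{j+m/2}\geq2^{j+2}$, Theorem \ref{CZ} (v) gives
\[
\sum_j\|K_{j+m}Q_{u_j}b_j\|_1\leq CB\,2^{-m/2}\|f\|_1 .
\]
A sum over an interval of indices is a difference of two tails. So Lemma \ref{max}, applied to $\Omega/B$, controls the other two terms, and
\begin{equation}\label{far}
\|\mathcal B_m\|_*\leq CB\,m\,2^{-m/24}\|f\|_1,\qquad m\geq4 .
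\end{equation}

Combining \eqref{trivial}, \eqref{near} and \eqref{far}, we obtain
\[
\sum_{m\in\Z}\|\mathcal B_m\|_*\leq CA\|f\|_1\sum_{m\in\Z}\min\{1,\,2^{N-|m|/48}\}\leq CAN\|f\|_1 .
\]
In view of \eqref{split}, Lemma \ref{bounded} is proved, and so is Theorem \ref{main}.

\begin{remark}
Summing \eqref{L2} over the pieces of $\Omega$ shows that $\|T_\Omega\|_{2\to2}\leq C\|\Omega\|_{L\log L}$. By interpolation and duality,
\[
\|T_\Omega\|_{p\to p}\leq C\max\{p,p'\}\,\|\Omega\|_{L\log L},\qquad1<p<\infty,
\]
again with an absolute constant.
\end{remark}

\begin{remark}
Theorem \ref{main} concerns scalar functions and scalar homogeneous kernels. We do not obtain an absolute constant in the operator-valued theorem of \cite{HWWX}. Theorem \ref{CZ} splits $f$ into positive pieces, and has no counterpart of the off-diagonal terms needed there. Nor do we recover the bound of \cite{OSS} for the full vector of Riesz transforms. Finally, $M_\Omega$ averages against $dr/r$ rather than $r^{d-1}dr$. The case $\Omega=1$ therefore gives no dimension-free bound for the Hardy--Littlewood operator over balls.
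\end{remark}

\appendix
\section{Riesz transforms of higher order}

\begin{proof}[Proof of Corollary \ref{riesz}]
By \cite[Chapter III, \S3.3]{St2}, the kernel of $R_P$ is
\[
\mathrm{p.v.}\,\frac{\Gamma((k+d)/2)}{\pi^{d/2}\,\Gamma(k/2)}\,\frac{P(y)}{|y|^{d+k}} .
\]
Recall that
\[
|S^{d-1}|=\frac{2\pi^{d/2}}{\Gamma(d/2)},\qquad\E|Y|^k=\frac{2^{k/2}\,\Gamma((k+d)/2)}{\Gamma(d/2)} .
\]
Hence $R_P=T_\Omega$ with
\[
\Omega(\theta)=\frac{2\,\E|Y|^k}{2^{k/2}\,\Gamma(k/2)}\,P(\theta).
\]
This function has mean zero, because $P$ is harmonic and $P(0)=0$. Moreover,
\[
(\E|Y|^k)^2\,\|P\|_{L_2(\sigma)}^2\leq\E|Y|^{2k}\,\|P\|_{L_2(\sigma)}^2=\|P\|_{L_2(\gamma)}^2 .
\]
Since $\|\Omega\|_{L\log L}\leq C\|\Omega\|_{L_2(\sigma)}$, the corollary follows from Theorem \ref{main}.
\end{proof}

\end{document}
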